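\documentclass{amsart}
\usepackage{amsmath, amssymb, enumerate}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\kk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Complete intersections and log smooth pairs]{K-stability of complete intersections of linear codimension and of log smooth pairs on projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q20, 14J45, 14M10}

\begin{abstract}
We prove that every smooth $n$-dimensional complete intersection of $c$ hypersurfaces, with degrees between $3$ and $d$, is K-stable as soon as $n\geq 80d^7c$. Thus the codimension may be a fixed proportion of the dimension, which is the largest order of magnitude that the Fano condition permits. In the same range we determine all the cone angles for which projective space carries a K\"ahler-Einstein metric along a given simple normal crossing divisor. The proof compares a complete intersection with a K-polystable limit by means of the variety of lines through the generic point, and it requires no classification of the limit.
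\end{abstract}
\maketitle

\section{Introduction}

For which angles $\beta_j$ is a log smooth pair $(\PP^N,\sum(1-\beta_j)D_j)$ K-stable? The answer is classical for $N=1$ \cite{Troyanov, LuoTian}, and Fujita found it for hyperplane arrangements \cite{Fujita-arr}. For one hypersurface and $\beta$ close to one, Gallardo, Martinez-Garcia and Spotti \cite{GMS} used the moduli continuity method to reduce the question to Geometric Invariant Theory, conditionally on the Gap Conjecture. An unconditional proof is in \cite{ADL}, the extension to other Fano varieties conjectured in \cite{GMS} is in \cite{Zhou}, and a proof of the Gap Conjecture has been announced in \cite{OpenAI}.

When the angles decrease, the pair eventually degenerates to a cone over an intersection of some of the $D_j$. The question for all angles therefore leads to the folklore conjecture that \emph{every smooth Fano complete intersection, other than a linear space or a quadric, is K-stable} \cite[Conjectures 1.1 and 1.2]{CDG}, \cite[Problem 6]{XZ}.

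For hypersurfaces, this conjecture has been proved in small index \cite{Fujita-index, AZ}, for cubics (by Kong--Shen--Zhao--Zhao and Pan--Wu in dimension at least five, see the account in \cite{LiuXu}), and for quartics and in dimension at most twice the degree \cite{LiuXu}. In higher codimension, the cases recorded in \cite{CDG} are intersections of two quadrics \cite{AGP}, two families of threefolds, and index one with dimension at least ten times the codimension \cite{Zhuang}. The \emph{general} member of each family is K-stable \cite{CDG}; see also \cite{Hu}. Our first result treats every smooth member, for a number of equations that grows linearly with the dimension.

\begin{theorem}\label{thm:ci}
Let $X\subset\PP^{n+c}$ be a smooth complex complete intersection of $c\geq 1$ hypersurfaces of degrees $3\leq d_1\leq\dots\leq d_c\leq d$. If
$$n\geq 80\,d^7c,$$
then $X$ is K-stable. In particular, $X$ admits a K\"ahler-Einstein metric.
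\end{theorem}

The variety $X$ is Fano only if $n\geq\sum(d_j-1)\geq 2c$, so the dependence on $c$ is of optimal order. Theorem \ref{thm:ci} leads to a complete answer to the opening question in the corresponding range.

\begin{theorem}\label{thm:log}
Let $D_1+\dots+D_m\subset\PP^N$ be a simple normal crossing divisor and let $d_j=\deg D_j$. Suppose that $c\geq1$ of its components have degrees between $3$ and $d$, that the others are hyperplanes, and that $N-m\geq 80d^7c$. For $\beta_j\in(0,1)\cap\mathbb Q$, the pair $(\PP^N,\sum(1-\beta_j)D_j)$ is K-semistable if and only if
\begin{equation}\label{eq:troyanov}
d_j\beta_j\ \geq\ 1-\frac1{N+1}\sum_{i=1}^m(1-\beta_i)d_i\qquad\text{for all } j.
\end{equation}
It admits a K\"ahler-Einstein metric with cone angles $2\pi\beta_j$ along the $D_j$ if and only if all these inequalities are strict, in which case it is K-stable.
\end{theorem}

For $N=1$, the strict form of \eqref{eq:troyanov} is Troyanov's condition.

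The moduli continuity method normally proceeds by identifying all the K-polystable limits. We extract just two numerical facts from the limit and do the remaining work on $X$. Write $e=\sum(d_j-1)$, and let $r=n+1-e$ be the Fano index. The steps are the following.
\begin{enumerate}[(1)]
\item If $X$ is not K-polystable, a K-polystable limit $X'$ of its general deformations defines a valuation with log discrepancy $A>0$ and expected vanishing order $S\geq A/r$. The image of $X'$ under the limiting hyperplane system has codimension at most $2e$ (Lemmas \ref{lem:BX} and \ref{lem:rho}).
\item The lines through the generic point are cut out by $e$ forms. We bound $(n+1)S-A$ by the orders to which these forms fail to remain a regular sequence modulo the valuation (Proposition \ref{prop:lines}).
\item A failure to high order implies that one of the defining equations is approximately a short sum of products (Proposition \ref{prop:strength}). The smoothness of $X$ limits the accuracy of such an approximation (Proposition \ref{prop:smooth}).
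\item We apply (3) twice, crudely to all the forms and more precisely to a fixed proportion of them. Together, the two estimates give $S<A/r$.
\end{enumerate}

Section \ref{sec:lines} contains step (2) and Section \ref{sec:strength} contains step (3). In Section \ref{sec:proofs} we prove both theorems, give examples and explain what remains open.

\begin{rmk}
Several ingredients have a history. Lemma \ref{lem:BX} is the comparison of two fillings due to Blum and Xu \cite{BX}, and jet slope estimates like Lemma \ref{lem:rho} are used for quartics in \cite{LiuXu}. The sections $Z_{jk}$ in Section \ref{sec:lines} define Pukhlikov's hypertangent divisors \cite{Pukhlikov}, and the concave function appearing there is a Chebyshev transform in the sense of \cite{WN}. Obtaining a sum of products from a Taylor expansion goes back to Schmidt \cite{Schmidt}, see also \cite{KLP}. Proposition \ref{prop:smooth} is a variant of the weight estimates used in the GIT of smooth complete intersections \cite{Benoist-qp}.
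\end{rmk}

\section{Expected vanishing order and lines through the generic point}\label{sec:lines}

Let $N=n+c$ and assume $r\geq3$. Let $\OO_0$ be the local ring of a point on a smooth complex curve, with uniformiser $t$ and fraction field $K$. Let $f_1,\dots,f_c\in\OO_0[x_0,\dots,x_N]$ be forms of degrees $d_j$ that define a smooth family $\cX$ of complete intersections, with special fibre $X$ and homogeneous coordinate ring $R=\bigoplus R_l$. Let $\cX'$ be a normal projective model of the same generic fibre, with integral special fibre $X'$. We write $v=\operatorname{ord}_{X'}$, so that $v(t)=1$, and we denote by $\OO$, $F$ and $\kappa$ its valuation ring, fraction field and residue field.

We take $x_0$ to be a general complex linear form. Then the generic point $\xi=(x_1/x_0,\dots,x_N/x_0)$ lies in $\OO^N$. For $s\in R_l\otimes K$ put $v(s)=v(s/x_0^l)$. Let $\Sigma_l$ be the supremum of $\sum v(s_i)$ over all $\OO_0$-bases $\{s_i\}$ of $R_l$, and set
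$$S=\liminf_{l\to\infty}\frac{\Sigma_l}{l\,\rk R_l}.$$

\begin{lemma}\label{lem:der}
Let $F'/K$ be a finitely generated extension with a discrete valuation $w$ extending that of $K$. Let $u_1,\dots,u_m$ be a transcendence basis that lies in the valuation ring and whose residues are algebraically independent over $\mathbb C$. Then $w(\partial g/\partial u_i)\geq w(g)$ for all $g\in F'$.
\end{lemma}
\begin{proof}
On $K(u)$ the valuation is the Gauss valuation, so the claim holds there and on the completion. The residue characteristic is zero. Hence the completion of $F'$ is obtained by making an unramified extension and then adjoining a root $\pi$ of $\zeta t$, for some unit $\zeta$. The derivation $\partial=\partial/\partial u_i$ kills $t$ and preserves the integers of the unramified extension. Finally, $\partial\pi/\pi$ is a rational multiple of $\partial\zeta/\zeta$, so it is integral.
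\end{proof}

Choose $u_1,\dots,u_n\in\OO$ lifting a transcendence basis of $\kappa$. By Lemma \ref{lem:der}, the derivations $\partial_i=\partial/\partial u_i$ form a basis of $B=\operatorname{Der}_{\OO_0}(\OO)$. The map $\partial\mapsto\partial\xi$ embeds $B$ in the tangent space $T\subset\OO^N$ of $\cX/\OO_0$ at $\xi$, which is a direct summand of rank $n$ by smoothness. There is a basis $e_1,\dots,e_n$ of $T$ such that
\begin{equation}\label{eq:exponents}
B=\bigoplus\OO\,t^{\alpha_i}e_i,\qquad\alpha_1\geq\dots\geq\alpha_n\geq0.
\end{equation}
The sum $A=\sum\alpha_i$ is the log discrepancy of $X'$ with respect to $(\cX,X)$.

Let $y_1,\dots,y_n$ be the coordinates dual to the $\partial_i$. We give $P=F[y]=\Sym(T\otimes F)^*$ the Gauss valuation with unit ball $\OO[y]=\Sym B^*$. Subspaces, quotients and their exterior powers receive the induced valuations. For $2\leq k\leq d_j$, let
$$q_{jk}\in\OO[y]$$
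be the term of degree $k$ in the Taylor expansion of $f_j(1,\cdot)$ at $\xi$, restricted to $T$. Notice that $q_{jd_j}$ is the restriction of $f_j(0,\cdot)$.

These $e$ forms define the scheme of lines through $\xi$. All such lines are free, so this scheme is smooth of dimension $r-2=n-1-e\geq1$ \cite[II.3]{Kollar}. Therefore the $q_{jk}$ form a regular sequence and generate a prime ideal. Since $P$ is graded, the same is true of every subcollection.

\begin{dfn}\label{dfn:contact}
Let $q_1,\dots,q_a$ be distinct forms among the $q_{jk}$, and let $\mathcal A$ be the image of $\OO[y]$ in the domain $P/(q_1,\dots,q_{a-1})$. Consider the finitely many valuations $w$ of its fraction field that are centred at a minimal prime of $t\mathcal A$, normalised by $w(t)=1$. The \emph{contact} of $q_a$ with $q_1,\dots,q_{a-1}$ is the largest of the numbers $w(q_a)$.
\end{dfn}

\begin{prop}\label{prop:lines}
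Let $m_{jk}$ be real numbers. Suppose that, for each $2\leq k_0\leq d$, the forms $q_{jk}$ with $k\leq k_0$ can be ordered so that each $q_{jk}$ has contact at most $m_{jk}$ with its predecessors. Then
$$(n+1)S\ \leq\ A+\sum_{j,k}\frac{m_{jk}}{k(k-1)}.$$
\end{prop}

We need a way to normalise bases. Let $Q$ be a polynomial ring over $F$ in specified variables of positive degrees, and let $g$ be a homogeneous regular sequence. The terms of the Koszul resolution of $(Q/g)_l$ have monomial bases. A basis of $(Q/g)_l$ thus makes the augmented complex into a based exact complex, which has a determinant in $F^*$ \cite[Appendix A]{GKZ}. We call the basis \emph{unimodular} if this determinant is a unit of $\OO$. The notion does not depend on the order of $g$, and it has the following properties.
\begin{enumerate}[(U1)]
\item If $g$ is defined over $\OO$ and remains regular modulo $t$, then a basis is unimodular exactly when its determinant with respect to an $\OO$-basis is a unit. Indeed, the complex is then exact over $\OO$.
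\item Suppose that $g$ depends polynomially on a parameter, that it is regular for all values of the parameter in $\overline F$, and that a fixed set of polynomials is a basis for all these values. Then unimodularity does not depend on the parameter, since the determinant is an invertible function on $\mathbb A^1$.
\item If $g=(g',q)$, then unimodular bases of the outer terms of
$$0\to(Q/g')_{l-\deg q}\xrightarrow{\ q\ }(Q/g')_l\to(Q/g)_l\to0$$
combine to a unimodular basis of the middle term, since the Koszul complex of $g$ is a mapping cone.
\end{enumerate}
For quotients of $P$, the specified variables will be coordinates $y'$ on the lattice $T$, rather than on $B$.

\begin{proof}[Proof of Proposition \ref{prop:lines}]
Let $g_1,\dots,g_e$ be the $q_{jk}$ in order of increasing degree, and let $g_{e+1},\dots,g_{n-1}$ be general linear forms. Together they cut out a reduced finite scheme. Put $k_a=\deg g_a$ for $a<n$, put $k_n=1$, and let $\kk=(k_1,\dots,k_n)$. In each degree choose forms that give a unimodular basis of $P/(g_1,\dots,g_{n-1})$. For $\nu\in\mathbb N^n$, let $\cB_\nu$ be the set of products
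$$g_1^{\nu_1}\cdots g_{n-1}^{\nu_{n-1}}\,b,$$
where $b$ runs over the chosen forms of degree $\nu_n$. By (U3), the sets $\cB_\nu$ with $\nu_1=\dots=\nu_a=0$ give, in each degree, a unimodular basis of $P/(g_1,\dots,g_a)$.

Filter each $P_l$ by the spans of the $\cB_{\nu'}$ with $\nu'\geq\nu$ in the lexicographic order. This filtration is multiplicative, and its graded ring is a polynomial ring in $n-1$ variables over $P/(g_1,\dots,g_{n-1})$. Let $\omega(\nu)$ be the valuation of $\bigwedge\cB_\nu$ in the corresponding graded piece. For $\mathbf h\in(0,\infty]^n$ and $\eps>0$ define
$$\Av_\eps(\mathbf h)=\eps\,\frac{\sum_\nu \exp(-\eps\,\mathbf h\cdot\nu)\,\omega(\nu)}{\sum_\nu \exp(-\eps\,\mathbf h\cdot\nu)\,|\cB_\nu|},$$
where $h_a=\infty$ restricts the sums to $\nu_a=0$. Let $\kk'$ be obtained from $\kk$ by subtracting $1$ from the first $e$ entries. Let $\kk^{(k_0)}$ be obtained from $\kk$ by changing to $\infty$ those of the first $e$ entries that are at most $k_0$. All limits below are taken as $\eps\to0$.

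\smallskip\noindent\emph{Step 1.} We claim that
\begin{equation}\label{eq:step1}
\lim\Av_\eps(\kk)=A,\qquad \lim\Av_\eps(\kk^{(k_0)})\geq A-\sum_{j}\sum_{k\leq k_0}\frac{m_{jk}}k.
\end{equation}
List the $q_{jk}$ with $k\leq k_0$ as $q_1,q_2,\dots$, in the order provided by the hypothesis. Let $\pi_a(l)$ be the valuation of the wedge of a unimodular basis of $(P/(q_1,\dots,q_a))_l$. Then $\pi_0(l)=\frac{lA}{n}\dim P_l$. If $q_a=q_{jk}$ and $\mathcal A$ is as in Definition \ref{dfn:contact}, then (U3) gives
$$\pi_a(l)=\pi_{a-1}(l)-\pi_{a-1}(l-k)-\operatorname{length}\big((\mathcal A/q_a)_{\mathrm{tors}}\big)_l,$$
where torsion is taken over $\OO$. The last term is a polynomial for large $l$. At a minimal prime $\mathfrak p$ of $t\mathcal A$ we have $\operatorname{length}\mathcal A_{\mathfrak p}/q_a\leq m_{jk}\operatorname{length}\mathcal A_{\mathfrak p}/t$, as one sees on the normalisation. The length of the torsion is therefore at most $(m_{jk}+o(1))\rk\mathcal A_l$. By induction, $\pi_a(l)$ is a polynomial for large $l$, and
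$$\pi_a(l)=\Big(\frac{\sigma_a}{n-a}+o(1)\Big)\,l\,\dim\big(P/(q_1,\dots,q_a)\big)_l,\qquad\sigma_0=A,\quad\sigma_a\geq\sigma_{a-1}-\frac{m_{jk}}k.$$
For $a=0$, and for the last value of $a$, the ideal $(q_1,\dots,q_a)$ is a step of our filtration. In these two cases $\pi_a(l)$ is the sum of the relevant $\omega(\nu)$ with $\kk\cdot\nu=l$. The mean of $l$ in the corresponding average is asymptotic to $(n-a)/\eps$, and \eqref{eq:step1} follows.

\smallskip\noindent\emph{Step 2.} We claim that
\begin{equation}\label{eq:step2}
\liminf\Av_\eps(\kk')\geq(n+1)S.
\end{equation}
After a linear change over $\OO$ to coordinates $(x_0,y',z)$, the point $\xi$ is $(1,0,0)$ and
$$f_j=x_0^{d_j-1}z_j+\sum_{k\geq2}x_0^{d_j-k}f_{jk}(y',z),\qquad f_{jk}(y',0)=q_{jk}.$$
Introduce variables $Z_{jk}$ of degree $k-1$ for $2\leq k\leq d_j$, and put $z_j=-Z_{j2}$ and $Z_{j,d_j+1}=0$. Eliminating the $Z_{jk}$ with $k\geq3$ shows that
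\begin{equation}\label{eq:presentation}
R\otimes\OO=\OO[x_0,y',Z]\big/\big(x_0Z_{jk}-f_{jk}(y',z)-Z_{j,k+1}\big)_{j,k}.
\end{equation}
By descending induction on $k$, the section $Z_{jk}$ vanishes to order at least $k$ at $\xi$. Its leading form is then $q_{jk}$.

For each $\nu$ with $\kk'\cdot\nu\leq l$, take the elements of $\cB_\nu$, replace each of the factors $g_1,\dots,g_e$ by the corresponding $Z_{jk}$, and multiply by $x_0^{l-\kk'\cdot\nu}$. We obtain elements of $R_l\otimes F$ whose leading forms at $\xi$ are the elements of the $\cB_\nu$, so they are linearly independent. They form a basis, because \eqref{eq:presentation} has the same Hilbert series as $(P/(q_{jk}))[x_0,Z]$.

This basis is unimodular. To see it, multiply all the variables $Z$ in the relations \eqref{eq:presentation} by a parameter. When the parameter vanishes the relations become $-q_{jk}$ and the basis is unimodular, so (U2) applies. By (U1), the basis has unit determinant with respect to any $\OO_0$-basis $\{s_i\}$ of $R_l$.

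Expand the $s_i/x_0^l$ at $\xi$ in the coordinates $u$. By Lemma \ref{lem:der}, every maximal minor of the matrix of Taylor coefficients has valuation at least $\sum v(s_i)$. The same then holds for the new basis. In each degree, choose a set of monomials whose minor computes the valuation of the wedge of the leading forms of that degree. The maximal minor given by all these monomials is block triangular. Hence
$$\sum v(s_i)\ \leq\ v\Big(\bigwedge_{\kk'\cdot\nu\leq l}\ \bigwedge\cB_\nu\Big)\ \leq\ \sum_{\kk'\cdot\nu\leq l}\omega(\nu).$$
For the second inequality, filter the span of these $\cB_\nu$ lexicographically; the maps from its graded pieces to those of $P$ do not decrease valuations. Now multiply by $\exp(-\eps l)$, sum over $l$, and divide by $\sum\exp(-\eps l)\rk R_l$. The mean of $l$ is asymptotic to $(n+1)/\eps$, which gives \eqref{eq:step2}.

\smallskip\noindent\emph{Step 3.} Put $\gamma_k=\frac1{k(k-1)}$ for $2\leq k<d$ and $\gamma_d=\frac1{d-1}$, so that $\sum_{k\geq k_0}\gamma_k=\frac1{k_0-1}$. We claim that
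\begin{equation}\label{eq:step3}
\limsup\Big(\Av_\eps(\kk')+\sum_{k=2}^d\gamma_k\Av_\eps(\kk^{(k)})-2\Av_\eps(\kk)\Big)\leq0.
\end{equation}
Make a finite extension of the valued field $F$ so that the points cut out by $g_1,\dots,g_{n-1}$ are rational, and represent them by vectors $p_1,\dots,p_\Delta$. This does not change $\omega$. For $\nu_n$ at least some $l_0$, evaluating $b$ at these vectors identifies the graded piece of index $\nu$ with $F^\Delta$, compatibly with products. Let $\omega_i(\nu)$ be the largest valuation of an element of this piece whose first $i$ coordinates are $(0,\dots,0,1)$. Each $\omega_i$ is superadditive, and
$$\omega(\nu)=\sum_i\omega_i(\nu)+\varphi(\nu_n)$$
for some function $\varphi$. The distribution of $\nu_n$ is the same in all the averages and $1+\sum\gamma_k=2$, so $\varphi$ cancels from \eqref{eq:step3}.

The ring $P$ is finite and free over $F[g_1,\dots,g_{n-1},\ell]$ for a general linear form $\ell$. It follows that the $\omega_i(\nu)$, and also $\omega(\nu)$ for $\nu_n<l_0$, are $O(1+|\nu|)$. In particular the terms with $\nu_n<l_0$ do not affect the limit. We apply the multivariate Fekete lemma \cite[\S3]{WN} on each face of the orthant that contains the last axis. It shows that $\frac\eps\Delta\sum_i\omega_i(\nu)$ converges to a limit $G(x)$ whenever $\eps\nu$ tends, within that face, to a point $x$ of its relative interior. The function $G$ is positively homogeneous and superadditive.

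By dominated convergence, each $\Av_\eps(\mathbf h)$ in \eqref{eq:step3} may thus be replaced by the expectation of $G(U/\mathbf h)$. Here $U_1,\dots,U_n$ are independent standard exponential variables and the division is coordinatewise. A direct check of each coordinate gives
$$U/\kk'+\sum_k\gamma_k\,U/\kk^{(k)}=2\,U/\kk,$$
so superadditivity proves \eqref{eq:step3}. The proposition follows from \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3}.
\end{proof}

\section{Approximate decompositions of the equations}\label{sec:strength}

We keep the notation of Section \ref{sec:lines}. Let $\lambda_0=x_0,\lambda_1,\dots,\lambda_N$ be an $\OO_0$-basis of the lattice $\{\lambda\in R_1\otimes K: v(\lambda)\geq0\}$. The residues of the $\lambda_i/x_0$ are linearly independent over $\mathbb C$, and they define a rational map $X'\dashrightarrow\PP^N$. Let $\rho$ be the codimension of its image. After reordering the $\lambda_i$, we may choose the transcendence basis $u$ so that
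\begin{equation}\label{eq:linear}
u_i=\lambda_i/x_0\qquad\text{for }1\leq i\leq N-\rho.
\end{equation}

\begin{dfn}
A form in $y$, over a valued extension $(F',w)$ of $F$, has \emph{strength at most $s$ at level $\mu$} if it can be written as $\sum_{i=1}^sg_ih_i+E$, where $g_i$ and $h_i$ are forms of positive degree over $F'$ and the coefficients of the form $E$ have valuation at least $\mu$.
\end{dfn}

No bound is imposed on the $g_i$ and $h_i$. We call a vector $p=(p_j)$ \emph{primitive} if $\min w(p_j)=0$.

\begin{prop}\label{prop:strength}
Let $q_b=q_{j_bk_b}$, for $1\leq b\leq a$, be distinct forms. Put $d_0=d_{j_a}$ and $k=k_a$, and assume that $d_{j_b}\leq d_0$ for all $b$. Let $\mu$ be the contact of $q_a$ with its predecessors. Then, over some valued extension of $F$, there is a primitive vector $p$ supported on $\{j_b: d_{j_b}=d_0,\ k_b=k\}$ such that $\sum p_jq_{jd_0}$ has strength at most
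$$s=(k-1)(d_0-k+1)(a-1)+2(d_0-k)(a-1+\rho)$$
at level $\mu$.
\end{prop}
\begin{proof}
Let $F'$ be the fraction field of $P/(q_1,\dots,q_{a-1})$, let $w$ compute the contact, and let $\eta_i\in F'$ be the image of $y_i$. The components of $\operatorname{Spec}\mathcal A/t$ have dimension $n-a+1$. So there is a set $J$ of $n-a+1$ indices such that the residues of the $\eta_i$, for $i\in J$, are algebraically independent over $\kappa$. Lemma \ref{lem:der} applies to the transcendence basis $(u,\eta_J)$ of $F'/K$.

We first expand in $\eta$. The projection of $\{q_1=\dots=q_{a-1}=0\}$ to the coordinates in $J$ is \'etale at $\eta$. Hence in $F'[[y]]$ we have
$$q_a(\eta+y)+\sum_{b<a}h_b(y)\,q_b(\eta+y)=E(y_J),$$
where $E$ is the Taylor series of $q_a(\eta)\in F'$ with respect to $\eta_J$. Its coefficients have valuation at least $\mu$. Put $\pi_b=h_b(0)$ and $\pi_a=1$, and let $q_b^{(k)}$ be the part of degree $k$ of $q_b(\eta+y)$. Since $q_b(\eta)=0$ for $b<a$, taking parts of degree $k$ shows that
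$$\Theta=\sum_{b\leq a}\pi_b\,q_b^{(k)}$$
has strength at most $(k-1)(a-1)$ at level $\mu$.

Next we vary $\xi$. Let $\nabla=\sum y_i\,\partial/\partial u_i$ act on $F'[y]$ through the coefficients, with $\eta_J$ held fixed. This derivation raises degrees by one and does not decrease valuations. By the Leibniz rule, $\nabla^{d_0-k}\Theta$ has strength at most $(k-1)(d_0-k+1)(a-1)$ at level $\mu$.

To compute $\nabla^{d_0-k}\Theta$, use the affine coordinates $\lambda_l/x_0$ on $\mathbb A^N_K$, and consider the vectors
$$Y=\nabla\xi=\sum y_i\,\partial_i\xi,\qquad H=\sum\eta_i\,\partial_i\xi.$$
By \eqref{eq:linear}, we have $Y_l=y_l$ and $H_l=\eta_l$ for $l\leq N-\rho$. Thus $\nabla$ kills all but $\rho$ of the $Y_l$, and all but $\rho+a-1$ of the $H_l$. Let $\mathfrak b$ be the ideal generated by all $\nabla^i\pi_b$, $\nabla^iH_l$ and $\nabla^iY_l$ with $1\leq i\leq d_0-k$. It has at most $2(d_0-k)(a-1+\rho)$ nonzero generators. Their degrees lie between $1$ and $d_0-1$, because $k\geq2$.

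The form $q_b^{(k)}$ vanishes unless $k_b\geq k$. In that case it is a polynomial over $K$ in $\xi$, $H$ and $Y$, of degree at most $d_{j_b}-k_b\leq d_0-k$ in $\xi$. Modulo $\mathfrak b$, only the terms in which all $d_0-k$ derivatives fall on distinct factors $\xi_l$ survive in $\nabla^{d_0-k}\Theta$. Such terms occur only when $d_{j_b}=d_0$ and $k_b=k$, and we find
$$\nabla^{d_0-k}\Theta\ \equiv\ \frac{d_0!}{k!}\sum_{d_{j_b}=d_0,\ k_b=k}\pi_b\,q_{j_bd_0}\pmod{\mathfrak b}.$$
The sum on the right therefore has strength at most $s$ at level $\mu$. Since $\pi_a=1$, rescaling its coefficient vector to make it primitive does not lower the level.
\end{proof}

We now use the smoothness of $X$. Let $\bar f_j$ be its equations. We regard $\overline T=T\otimes\kappa$ as a subspace of $\kappa^{N+1}$ of codimension $c+1$, contained in $\{x_0=0\}$. For a form $f$, let $\Crit(f)$ be the affine cone on which its differential vanishes. If $p$ is primitive and supported on equations of a single degree, with reduction $\bar p$, we set
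$$\sigma(p)=\dim\Crit\Big(\sum\bar p_j\bar f_j\big|_{\overline T}\Big).$$

\begin{prop}\label{prop:smooth}
Let $p$ be primitive and supported on the equations of degree $d_0$. Suppose that $\sum p_jq_{jd_0}$ has strength at most $s$ at level $\mu$. If $\tau\geq2s+\sigma(p)$ and $1\leq i\leq n-\tau$, then
$$\mu\leq\alpha_i+(d_0-1)\,\alpha_{n+1-i-\tau}.$$
\end{prop}
\begin{proof}
We may assume that the valued field is algebraically closed. Write $f=\sum p_jq_{jd_0}=\sum g_lh_l+E$. Choose $\sigma(p)$ integral linear forms on $T$ whose reductions have no common zero on $\Crit(\bar f)$ other than the origin. These linear forms, the $g_l$, the $h_l$, and the derivatives of $f$ along $e_1,\dots,e_{i-1}$ are at most $i+\tau-1$ forms of positive degree. Hence they have a common nonzero root $y$ in the span of the last $i+\tau$ vectors $e_l$.

Scale $y$ to be primitive in $T$. By \eqref{eq:exponents}, $t^{\alpha_{n+1-i-\tau}}y$ is integral with respect to $B$. For $l\geq i$, the derivative of $f$ at $y$ along $e_l$ equals that of $E$. Its valuation is therefore at least $\mu-\alpha_i-(d_0-1)\alpha_{n+1-i-\tau}$. If this number were positive, the reduction of $y$ would be a nonzero point of $\Crit(\bar f)$ killed by the chosen linear forms, which is impossible.
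\end{proof}

\begin{lemma}\label{lem:sigma}
Assume $3\leq d_1\leq\dots\leq d_c$, and replace the equations of each degree by general complex linear combinations of them. Let $p$ be primitive and supported on equations of a single degree.
\begin{enumerate}[(i)]
\item We always have $\sigma(p)\leq2c$.
\item If $p$ is supported on $\{1,\dots,h\}$, then $\sigma(p)\leq e-c+h$.
\item If $p$ is supported on $\{1\}$, then $\sigma(p)\leq e-2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $f_{\bar p}=\sum\bar p_j\bar f_j$. This form vanishes on $\Crit(f_{\bar p})$, which meets the cone over $X$ only at the origin. Hence $\dim\Crit(f_{\bar p})\leq c-1$. Restricting a form to a subspace of codimension $m$ raises the dimension of its critical locus by at most $m$. This gives (i).

For (iii), the restriction of $\bar f_1$ to the affine tangent space at the reduction of $\xi$ has a critical locus of dimension at most $2c-1$. The subspace $\overline T$ is a general hyperplane in that tangent space, since $x_0$ is general. Bertini's theorem gives $\sigma(p)\leq2c-2\leq e-2$.

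For (ii), let $c_3$ be the number of cubics, so that $e\geq3c-c_3$. If $c_3<h$, the claim follows from (i). Otherwise $\bar p$ lies in a general $\PP^{h-1}$ inside the linear system $\PP^{c_3-1}$ of cubics. Let $\Xi\subset\PP^{c_3-1}$ be a component of the closed locus where $\dim\Crit\geq m$, for some $m\geq1$. Choose a component of $\{(\bar p,x):\bar p\in\Xi,\ x\in\Crit(f_{\bar p})\}$ that dominates $\Xi$ with fibres of dimension at least $m$. Differentiating the identity $f_{\bar p}(x)=0$ along it shows that $f_{\dot p}$ vanishes on a general fibre, for every $\dot p$ in the corresponding affine tangent space of $\Xi$. These are $c_3-\operatorname{codim}\Xi$ independent equations of $X$, so $m\leq c-c_3+\operatorname{codim}\Xi$.

A general $\PP^{h-1}$ misses those $\Xi$ of codimension at least $h$. Therefore $\dim\Crit(f_{\bar p})\leq c-c_3+h-1$, and $\sigma(p)\leq2c-c_3+h\leq e-c+h$.
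\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We use the following results.
\begin{enumerate}[(a)]
\item A general Fano complete intersection of given multidegree is K-stable, unless it is a linear space or a quadric \cite[Theorem 1.3]{CDG}.
\item A family of K-semistable Fano varieties over a punctured curve extends, after finite base change, to a $\mathbb Q$-Gorenstein family with a K-polystable klt Fano special fibre. A log Fano pair is K-polystable if and only if it admits a weak K\"ahler-Einstein metric \cite{LXZ}.
\item The tangent sheaf of a K\"ahler-Einstein klt Fano variety is slope semistable with respect to the anticanonical polarisation \cite[Theorem A]{DGP}.
\end{enumerate}

Let $X$ be as in Theorem \ref{thm:ci}, with equations chosen as in Lemma \ref{lem:sigma}. By (a) and (b), there are families $\cX$ and $\cX'$ as in Section \ref{sec:lines} such that $\cX'$ is a $\mathbb Q$-Gorenstein Fano family and $X'$ is K-polystable. The next two lemmas contain all that we need to know about $X'$.

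\begin{lemma}\label{lem:BX}
We have $S\geq A/r$.
\end{lemma}
\begin{proof}
Let $l$ be large and divisible. The modules $R_{rl}=H^0(-lK_{\cX})$ and $H^0(-lK_{\cX'})$ are lattices in the same vector space, and the second one is $\{s: v(s)\geq lA\}$. Choose a basis $s_1,\dots,s_M$ of the first such that the $s_i'=t^{lA-v(s_i)}s_i$ form a basis of the second. Let $A'$ be the log discrepancy of the divisor $X$ with respect to $(\cX',X')$. The $\mathbb Q$-divisor $D'=\frac1{lM}\sum\operatorname{div}(s_i')$ on $\cX'$ satisfies
$$\operatorname{ord}_X(D')=A'+A-\frac1{lM}\sum v(s_i),$$
and it restricts to a basis type divisor on $X'$.

Fix $\eps>0$. As $X'$ is K-semistable, the pair $(X',(1-\eps)D'|_{X'})$ is klt for large $l$ \cite{BJ}. Inversion of adjunction gives $A'\geq(1-\eps)\operatorname{ord}_X(D')$. Letting $l\to\infty$ and then $\eps\to0$ proves the bound along the multiples of a fixed integer. Multiplication by $x_0$ shows that $\Sigma_{l+1}\geq\Sigma_l$, so the bound holds along all integers.
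\end{proof}

\begin{lemma}\label{lem:rho}
We have $\rho\leq2e$.
\end{lemma}
\begin{proof}
On the smooth locus of $X'$, the hyperplane bundle specialises to a line bundle $L$ with $L^r\cong\OO(-K_{X'})$, and the $\lambda_i$ give $N+1$ linearly independent sections of $L$. Filter the trivial bundle that they span by the kernels of the jet maps. The $j$-th graded piece is a subsheaf of $\Sym^j\Omega\otimes L$, of some rank $r_j$. We have $r_0=1$, $r_1=N-\rho$ and $\sum r_j=N+1$.

Normalise degrees by $\deg L=1$. By (c), the sheaf $\Sym^j\Omega\otimes L$ is semistable of slope $1-jr/n$. The degrees of the graded pieces add up to zero, so
$$N+\rho\leq\sum jr_j\leq(N+1)\frac nr.$$
Hence $\rho\leq1+(N+1)(e-1)/r\leq2e$, because $N+1\leq2r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ci}]
Put $h=\lceil c/(8d^2)\rceil$, $\tau^-=e-2$ and $\tau^+=3d^2e$. Define
$$\theta^\pm=\min_{1\leq i\leq n/3+2}\ \frac{\alpha_i+2\alpha_{n+1-i-\tau^\pm}}3.$$
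For $i$ in this range we have $i\leq n+1-i-\tau^+$. Consequently $\theta^-\leq\theta^+\leq\alpha_i$. Moreover, for every $d_0\geq3$,
\begin{equation}\label{eq:degree3}
\min_i\big(\alpha_i+(d_0-1)\alpha_{n+1-i-\tau^\pm}\big)\leq d_0\,\theta^\pm.
\end{equation}

\emph{The upper bound for $S$.} Order the forms $q_{jk}$ by increasing $d_j$. Among those with a given value of $d_j$, put the top forms $q_{jd_j}$ first, in order of $j$. For each $k_0$, give the forms with $k\leq k_0$ the induced order. Proposition \ref{prop:strength} then applies to every form and its predecessors. By Lemma \ref{lem:rho}, it gives
$$s\leq\Big(\frac{d^2}4+6(d-2)\Big)e\leq d^2e.$$
By Lemma \ref{lem:sigma}(i) we get $2s+\sigma(p)\leq\tau^+$. Proposition \ref{prop:smooth} and \eqref{eq:degree3} show that $q_{jk}$ has contact at most $d_j\theta^+$.

For the top forms $q_{jd_j}$ with $j\leq h$ we can do better. Their predecessors all come from the first $h$ equations, so $s\leq d^2h$ and $p$ is supported on $\{1,\dots,h\}$. If $h\geq2$, then $c\geq4d^2h$, and Lemma \ref{lem:sigma}(ii) gives
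$$2s+\sigma(p)\leq2d^2h+e-c+h\leq\tau^-.$$
If $h=1$, there are no predecessors, so $s=0$, and Lemma \ref{lem:sigma}(iii) gives the same bound. These $h$ forms thus have contact at most $d_j\theta^-$. Since $\sum_{k=2}^{d_j}\frac{d_j}{k(k-1)}=d_j-1$, Proposition \ref{prop:lines} yields
\begin{equation}\label{eq:upper}
(n+1)S\ \leq\ A+e\,\theta^+-\frac hd\,(\theta^+-\theta^-).
\end{equation}

\emph{The lower bound for $A$.} Notice that $n-\tau^-=r+1$. Among $\alpha_1,\dots,\alpha_{r+1}$, consider the disjoint triples
$$(\alpha_i,\ \alpha_{r+2-2i},\ \alpha_{r+3-2i}),\qquad1\leq i\leq(r+1)/3.$$
We have $r+3-2i\leq n+1-i-\tau^-$, so each triple has sum at least $3\theta^-$. If $i>\tau^+$, then $r+3-2i\leq n+1-i-\tau^+$, and the sum is at least $3\theta^+$. At most two entries are left over. Their indices are at most $n/3+2$, so each of them is at least $\theta^+$. Hence
\begin{equation}\label{eq:lower}
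A\ \geq\ (r+1)\,\theta^+-9d^2e\,(\theta^+-\theta^-).
\end{equation}

\emph{Conclusion.} The hypothesis on $n$ gives $r+1\geq72d^7c\geq9d^3e^2/h$. Combining \eqref{eq:upper} and \eqref{eq:lower}, we obtain
$$(n+1)S\leq\Big(1+\frac e{r+1}\Big)A.$$
On the other hand, Lemma \ref{lem:BX} says that $(n+1)S\geq(1+\frac er)A$. Therefore $A=0$.

The pair $(\cX,X)$ is plt, so $v=\operatorname{ord}_X$. The two families are then isomorphic in codimension one. Both are anticanonically polarised, so they are isomorphic, and $X\cong X'$ is K-polystable. The group $\operatorname{Aut}(X)$ is finite \cite{Benoist-sep}, so $X$ is K-stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Write $b_j=1-\beta_j$ and $\Delta_b=\sum b_jD_j$, and let $\gamma$ be the right-hand side of \eqref{eq:troyanov}. Then $-(K_{\PP^N}+\Delta_b)\sim_{\mathbb Q}(N+1)\gamma H$, where $H$ is a hyperplane. The divisor $D_j$ has log discrepancy $\beta_j$ and expected vanishing order $\gamma/d_j$. By the valuative criterion, \eqref{eq:troyanov} is necessary for K-semistability, and its strict form is necessary for K-stability. The pair has finite automorphism group, so for it K-stability and K-polystability coincide.

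Let $\Pi$ be the polyhedron defined by \eqref{eq:troyanov} and $b_j\geq0$. Summing the inequalities \eqref{eq:troyanov} shows that $\gamma>0$ on $\Pi$, so $\Pi$ is a polytope contained in $[0,1)^m$. For a fixed divisor over $\PP^N$, the log discrepancy minus the expected vanishing order is an affine function of $b$. It is therefore enough to prove K-semistability at the vertices of $\Pi$. At the origin this is clear.

At any other vertex we have $\gamma<1$, so $b_j=0$ and $d_j\beta_j=\gamma$ cannot hold together. Hence there is a set $I$ such that $d_j\beta_j=\gamma$ for $j\in I$ and $b_j=0$ for $j\notin I$. For $J\subset I$, put
$$Y_J=\bigcap_{j\in J}D_j,\qquad\Delta_J=\sum_{j\in I\setminus J}b_jD_j|_{Y_J}.$$
Adjunction gives $-(K_{Y_J}+\Delta_J)\sim_{\mathbb Q}\gamma(\dim Y_J+1)H$. The variety $Y_I$ is K-semistable by Theorem \ref{thm:ci}. We show by descending induction that every $(Y_J,\Delta_J)$ is K-semistable.

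Suppose that $(Y_J,\Delta_J)$ is K-semistable and let $j\in J$. Form the projective cone over this pair with respect to $d_jH$, and give the divisor at infinity the coefficient $1-\gamma/d_j=b_j$. The resulting pair is K-semistable by \cite[Proposition 2.11]{LZ}. It is a degeneration of $(Y_{J\setminus j},\Delta_{J\setminus j})$: if $f_j$ defines $D_j$, adjoin a variable $z$ of degree $d_j$, and use the family $\{f_j=tz\}$ with the divisor $\{z=0\}$ in place of $D_j$. Openness of K-semistability \cite{BLX} completes the induction. The case $J=\emptyset$ is the required statement.

Finally, suppose that all the inequalities are strict, and say $d_1\geq3$. The smooth hypersurface $D_1$ is GIT stable, so $(\PP^N,\eps D_1)$ is K-stable for small $\eps>0$ \cite[Theorem 1.4]{ADL}. The point $b$ is interior to $\Pi$, so it is a proper convex combination of $(\eps,0,\dots,0)$ and another point of $\Pi$. Hence $(\PP^N,\Delta_b)$ is K-stable. The metric exists by (b), and it has cone singularities by \cite{GP}.
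\end{proof}

\subsection{Explicit examples}
Let $D_1,\dots,D_c\subset\PP^N$ be smooth hypersurfaces of the same degree $d\geq3$ with normal crossings, and assume $N-c\geq80d^7c$. For rational $\beta\in(0,1)$, Theorem \ref{thm:log} says that $(\PP^N,(1-\beta)\sum D_j)$ is K\"ahler-Einstein exactly when
$$\beta>\frac{N+1-cd}{d\,(N+1-c)}.$$
The threshold does not depend on the hypersurfaces.

For a second example, take $\beta_j=1/k_j$, where $k_j\geq2$ divides $d_j$. Then $d_j\beta_j\geq1$, so \eqref{eq:troyanov} is strict. The orbifold metric lifts to the cover $\{z_j^{k_j}=f_j(x)\}_{j}$. Thus, in the range of Theorem \ref{thm:log}, all of these smooth weighted complete intersections are K\"ahler-Einstein.

\subsection{What remains open}
We have not proved the conjecture for all smooth Fano complete intersections. We made no attempt to optimise the constant $80d^7$, but some restriction on the index is built into the method: the slope estimate in Lemma \ref{lem:rho} gives no information when $r\leq n/2$. Quadratic equations are excluded for a different reason. In \eqref{eq:lower}, each large exponent is matched with two small ones, and this rests on \eqref{eq:degree3}, which needs $d_0\geq3$.

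Proposition \ref{prop:lines} is subject to neither restriction, as it only requires $r\geq3$. Better bounds for the contacts would therefore extend both theorems.

\end{document}
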